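\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title[A converse of the Poncelet theorem]
{A converse of the Poncelet theorem and the Birkhoff conjecture near a separatrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study billiards within analytic ovals in the Euclidean, Minkowski, spherical and hyperbolic planes, together with outer billiards.
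We prove that an oval is a conic as soon as its billiard is integrable along a single homoclinic trajectory of a hyperbolic periodic one.
This gives a converse of the Poncelet theorem: in each of the three Riemannian geometries, an oval with a unique non-degenerate diameter is an ellipse if it has Poncelet families with rotation number $n/(2n+1)$ for infinitely many $n$.
The oval is not assumed to be symmetric, algebraic or close to an ellipse, and the caustics need not be convex.
The proof continues the invariant curves near the separatrix into the complex domain, and shows that they close up into elliptic curves.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Periodic trajectories of the billiard within an ellipse come in families: if one trajectory closes, so do all those with the same caustic.
This is the Poncelet theorem.
It holds in every geometry of constant curvature, and Dragovi\'c and Radnovi\'c \cite{DR} established it, with Cayley-type conditions, for the pseudo-Euclidean ellipsoidal billiards of Khesin and Tabachnikov \cite{KT}.
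The converse question, whether such behaviour can occur for anything but a conic, is the Birkhoff conjecture \cite{Por}.
The aim of this paper is to answer it for analytic ovals when the families accumulate on a separatrix.

Let us recall what is known.
Near ellipses, rigidity is proved in \cite{ADK,KS,Kov}; see also \cite{Hua}.
Global results were obtained when the whole phase space is foliated by invariant curves \cite{Bia}, for centrally symmetric tables foliated up to rotation number $1/4$ \cite{BM22}, and for polynomial integrals \cite{Tab,BM17,Glu21}.
The recent preprint \cite{OAI} proves that a smooth Euclidean table is an ellipse if a whole collar of its boundary is foliated by caustics.
At the opposite end of the phase space, Innami \cite{Inn} showed that a Euclidean table is an ellipse if it has \emph{convex} caustics with rotation numbers tending to $1/2$; see also \cite{AB}.
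The envelope of an invariant curve need not be convex, so that theorem does not apply to general invariant curves.
Splitting of the separatrices of an ellipse under perturbations is studied in \cite{DRR}.

Our main result, Theorem \ref{th:main}, needs no information about the dynamics near the boundary.
It states that
\begin{quote}
\emph{an analytic oval is a conic if the passage along one homoclinic trajectory preserves Moser's local integral of a hyperbolic periodic trajectory.}
\end{quote}
The same proof works in the Euclidean, Minkowski, spherical and hyperbolic planes, and for outer billiards.
As a consequence we get, in Theorem \ref{th:poncelet}, that
\begin{quote}
\emph{an analytic oval in the Euclidean, spherical or hyperbolic plane, with a unique non-degenerate diameter, is an ellipse if it has Poncelet families with rotation number $n/(2n+1)$ for infinitely many $n$.}
\end{quote}
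The sequence of values of $n$ may be arbitrarily sparse.

Two earlier ideas are used.
The first, due to Ushiki \cite{Ush}, is that a saddle connection continues to a compact complex curve.
His argument is for entire maps, while a billiard map is defined only near the real domain and branches under continuation.
The second, introduced in \cite{OAI} for Euclidean billiards near the boundary, is that the ends of a finite piece of a trajectory determine its middle algebraically, and that this controls monodromy.
We combine them at a separatrix, where both ends are given by explicit formulae.

In Section \ref{sec:billiards}, we describe the five billiards in a common projective form.
In Section \ref{sec:chains}, we prove the algebraic determination in Proposition \ref{prop:det}, and we study what happens when two different chains of reflections have the same ends.
In Section \ref{sec:homoclinic}, we exclude branching in Proposition \ref{prop:nobranch}, construct elliptic curves in Proposition \ref{prop:tori}, and prove Theorem \ref{th:main}.
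Section \ref{sec:poncelet} contains the consequences for first integrals and periodic trajectories.

\section{Billiards in the planes with an absolute}\label{sec:billiards}

In this section, we fix the setting and derive the few local formulae that will be needed.
The projective description of the reflection is that of \cite{Tab,BM17,Glu21}.

\subsection{Billiard reflection}

By an \emph{oval} we mean a closed convex real-analytic curve with nowhere vanishing curvature in an affine plane.
The sphere is represented by the central projection of a hemisphere, and the hyperbolic plane by the Klein model.
A line $au+bv+c=0$ is a point $M=(a:b:c)$ of the dual plane.
Introduce a symmetric bilinear form by
$$
\langle M,M\rangle=a^2+b^2,\qquad a^2-b^2,\qquad a^2+b^2+c^2,\qquad a^2+b^2-c^2
$$
in the Euclidean, Minkowski, spherical and hyperbolic case respectively.
Its zero set is \emph{the absolute}.
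The reflection off a line $n$ acts on lines by
\begin{equation}\label{eq:R}
R_nM=2\frac{\langle M,n\rangle}{\langle n,n\rangle}\,n-M .
\end{equation}
Denote by $\cC$ the oval dual to the boundary of the table.
For the outer billiard, let $\cC$ be the boundary itself, placed in the chart $c=1$, and take $\langle M,M\rangle=c^2$; then $R_n$ is the central symmetry about $n$.
In the Minkowski case, $\langle n,n\rangle$ has four simple zeros on $\cC$, which correspond to the light-like tangents.
In the other cases it is positive on $\cC$.

A \emph{trajectory} is a sequence of points $n_j\in\cC$, with tangent lines $\Pi_j$, such that the points $M_j=\Pi_j\cap\Pi_{j+1}$ satisfy
$$
M_j=R_{n_j}M_{j-1}.
$$
It is determined by the point $(n_0,n_1)$ of $\cP=\cC\times\cC$, and the billiard map is $T(n_0,n_1)=(n_1,n_2)$.
A trajectory, or its initial point, is \emph{regular} if $n_0\neq n_1$ and no $n_j$ or $M_j$ belongs to the absolute.
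The last condition matters only in the Minkowski plane, where it excludes light-like segments and reflections off light-like tangents.

\begin{lemma}\label{lem:analytic}
For each $N$, the maps $n_j$, $M_j$ with $|j|\le N$ are analytic on $\cP$ outside a closed countable set.
This set contains no regular point, and no point $(n,n)$ with $n$ off the absolute.
The restrictions of these maps to an analytic arc through a regular point extend analytically to the whole arc.
\end{lemma}

\begin{proof}
The map $(n,\tilde n)\mapsto(n,\Pi\cap\tilde\Pi)$ is an analytic diffeomorphism of $\cP$ onto the surface of pairs $(n,M)$ with $M\in\Pi$.
So we only need to consider \eqref{eq:R}.
After clearing the denominator and removing common factors, its components have isolated common zeros on a surface, and none on an arc.
The statement follows by induction.
\end{proof}

Removing a closed countable set does not disconnect a surface.
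Thus \emph{an analytic identity between the $n_j$, $M_j$ and their derivatives holds on all of $\cP$ if it holds on an open subset}.
We will use this to carry information between a separatrix and the diagonal of $\cP$.

\subsection{The Lazutkin parameter and the area form}

Off the absolute, we may normalize the vectors by $\langle n,n\rangle=\langle M,M\rangle=1$, allowing complex factors.
The \emph{Lazutkin parameter} $s$ on $\cC$ is defined by $\det(n,n',n'')=1$, where the prime stands for $d/ds$.
Fix an arc $\cC_+\subset\cC$ on which the form is positive, and take $n$ and $s$ real there.
Since $\langle n,n'\rangle=0$, the reflection reads
\begin{equation}\label{eq:t}
M_{j-1}=\alpha_jn_j-t_jn_j',\qquad M_j=\alpha_jn_j+t_jn_j',\qquad \alpha_j^2+\langle n_j',n_j'\rangle t_j^2=1 .
\end{equation}

Let $\omega=\frac12\det(M,dM,dM)$.
Substituting either of the two vectors \eqref{eq:t}, and then using the differential of the last relation, we get
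\begin{equation}\label{eq:omega}
\omega=t\,(\alpha\,dt-t\,d\alpha)\wedge ds,\qquad \alpha\,\omega=t\,dt\wedge ds .
\end{equation}
In particular $T$ preserves $\omega$, the sign of $M$ being fixed by the orientation of the segment, or by $c=1$ for the outer billiard.
Near a regular trajectory, a constant multiple of $\omega$ is a real area form.

\begin{lemma}\label{lem:conic}
Consider trajectories on $\cC_+$ with small steps $\Delta_j=s_{j+1}-s_j$.
Then $\Delta_1=\Delta_0+O(\Delta_0^3)$.
If $t_p^2\equiv t_0^2$ for some $p\ge1$, then $\cC$ is a conic.
\end{lemma}

\begin{proof}
We have $n'''+\kappa n'+\lambda n=0$ for some functions $\kappa$, $\lambda$.
Hence
$$
\det\bigl(n(s),n'(s),n(s+\Delta)\bigr)=\frac{\Delta^2}2-\frac{\kappa\Delta^4}{24}-\frac{(2\kappa'+\lambda)\Delta^5}{120}+O(\Delta^6).
$$
The conditions $M_1\in\Pi_2$ and $M_0\in\Pi_0$ give $t_1/\alpha_1=\Delta_1/2+O(\Delta_1^3)$ and $t_1/\alpha_1=\Delta_0/2+O(\Delta_0^3)$, which proves the first claim.
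Calculating $\det(n_0,n_1,M_0)$ from the two expressions for $M_0$, we find
$$
\frac{t_1}{t_0}=\frac{\det(n_0,n_0',n_1)}{\det(n_1,n_1',n_0)}=1+\frac{\kappa'-2\lambda}{60}\,\Delta_0^3+O(\Delta_0^4).
$$
So $t_p^2\equiv t_0^2$ implies $\lambda=\kappa'/2$.
Then the coordinates of $n$ are quadratic forms in two solutions of $\psi''+\kappa\psi/4=0$.
\end{proof}

\section{Finite chains of reflections}\label{sec:chains}

Here we study algebraic relations between the segments of a trajectory, for an arbitrary oval.
The main statement is Proposition \ref{prop:det}.
In Section \ref{sec:two} we prepare the lemmas that will later exclude branching.

\subsection{Fields generated by the segments}

For $I\subset\Z$ and $i\in I$, denote by $\cL_I$ the field of functions on $\cP$ generated over $\C$ by the affine coordinates of the points $M_j$, $j\in I$, and by all their derivatives with respect to the affine coordinates of $M_i$.
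By the chain rule, it does not depend on $i$.
We write $\cL=\cL_{\Z}$, and $\overline\cL$ for its algebraic closure.
Since $\Pi_j$ joins $M_{j-1}$ with $M_j$ and touches its envelope at $n_j$, the coordinates of $\Pi_j$ and $n_j$ belong to $\cL_{\{j-1,j\}}$.

The map $T$ and the transposition of $n_0$ and $n_1$ induce automorphisms of $\cL$: \emph{the shift} $M_j\mapsto M_{j+1}$ and \emph{the reversal} $M_j\mapsto M_{-j}$.

\begin{proposition}\label{prop:det}
The field $\cL_{[0,N]}$ is algebraic over $\cL_{\{0,N\}}$.
\end{proposition}

For Euclidean billiards this principle is due to \cite{OAI}.
We use the same two ingredients: a finite system for functions of one variable, and a scaling in which the reflection points coalesce.

\begin{proof}
Let $N\ge2$.
It is enough to prove the statement for the fields generated over $\R$.
Choose affine coordinates $(u,v)$ in which a part of $\cC_+$ is the graph $v=\varphi(u)$, with $\varphi(u)=u^2/2+O(u^3)$.
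Let $\xi_j$ be the abscissa of $n_j$, and
$$
U=\{\,|\xi_0|<\delta,\ 0<\xi_1-\xi_0<\delta'\,\},\qquad \delta'\ll\delta\ll1.
$$
The functions $\xi_j=\xi_0+j(\xi_1-\xi_0)+O((\xi_1-\xi_0)^2)$ are analytic up to the diagonal, so $d\xi_1,\dots,d\xi_N$ are pairwise independent on $U$.

\emph{Step 1: a deformation with fixed ends.}
Suppose that a coordinate $z$ of some $M_j$ is transcendental over $\cL_{\{0,N\}}$.
Then there is a derivation $D$ of $\cL_{[0,N]}$ which vanishes on $\cL_{\{0,N\}}$ and has $Dz=1$.
Let $w=(w_1,w_2)$ be the coordinates of $M_0$.
Consider the ring generated by the coordinates of $M_0,\dots,M_N$ and $n_1,\dots,n_N$, the slopes of $\Pi_1,\dots,\Pi_N$, and all their $w$-derivatives.
It is countably generated, so there is a point $w^0$ of $U$ where $a$, $Da$, $D^2a$ are regular for all its elements $a$.
Set
$$
\hat a=\sum_{\beta}\bigl(e^{\varepsilon D}\partial_w^\beta a\bigr)(w^0)\,\frac{(w-w^0)^\beta}{\beta!}\ \in\ \R[[w-w^0]][\varepsilon]/(\varepsilon^3).
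$$
The map $a\mapsto\hat a$ is a ring homomorphism commuting with $\partial_w$.
Modulo $\varepsilon$ it is the Taylor expansion, and on the coordinates of $M_0$ and $M_N$ it is exactly the Taylor expansion.

This map preserves the incidences, the reflection law, and the tangency of $dn_j$ to $\Pi_j$.
Therefore $\hat M_j$ is obtained from $\hat M_{j-1}$ by the reflection in a formal curve
\begin{equation}\label{eq:mirrors}
v=\varphi(u)+\varepsilon f_j(u)+\varepsilon^2h_j(u),
\end{equation}
and the composition of these $N$ reflections does not depend on $\varepsilon$ modulo $\varepsilon^3$.
Since $Dz=1$, not all $f_j$ vanish.

\emph{Step 2: the deformation is analytic.}
The terms of order $\varepsilon$ give
\begin{equation}\label{eq:linear}
\sum_{j=1}^N\bigl(A_jf_j(\xi_j)+B_jf_j'(\xi_j)\bigr)=0,
\end{equation}
with vectors $A_j$, $B_j$ analytic on $U$.
Here $B_j$ vanishes nowhere.
Indeed, changing the slope of the $j$-th curve at $n_j$ leaves the tangent from $M_{j-1}$ unchanged to the first order, but moves the contact point along it, and thus moves $M_j$.

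We now use Abel's elimination.
Differentiate \eqref{eq:linear} $N-1$ times.
The highest terms are $\sum_jf_j^{(N)}(\xi_j)\,B_j\otimes(d\xi_j)^{N-1}$, and the powers $(d\xi_j)^{N-1}$ are linearly independent.
So the $f_j^{(N)}(\xi_j)$ are linear combinations of lower derivatives.
Hence the vector $Y=\bigl(f_j^{(i)}(\xi_j)\bigr)_{0\le i<N,\,1\le j\le N}$ satisfies a linear system $dY=\Omega Y$ with coefficients analytic on $U$.
A formal solution of such a system converges and continues along all paths, as one sees by integrating along rays.
The terms of order $\varepsilon^2$ give the same system for the $h_j$, with an analytic inhomogeneous term.

Since $U$ is simply connected, $f_j(\xi_j)$ and $h_j(\xi_j)$ continue to $U$, and they stay locally constant on the level curves of $\xi_j$.
The level curves with $|\xi_j|<\delta/2$ are connected.
We obtain real-analytic functions $f_j$, $h_j$ on one common interval around $0$.
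The $f_j$ are not all zero, and the composition of the reflections in \eqref{eq:mirrors} is independent of $\varepsilon$ modulo $\varepsilon^3$.

\emph{Step 3: scaling.}
Replace $(u,v,\varepsilon)$ by $(\rho u,\rho^2v,\rho^2\varepsilon)$ and let $\rho\to0$.
The curves \eqref{eq:mirrors} tend to the parabolas $v=u^2/2+\varepsilon f_j(0)$.
On each tangent line, the involution \eqref{eq:R} tends to the central symmetry about the contact point.
The limit reflection preserves $W=u^2-2v$ and adds $2\sqrt{W+2\varepsilon f_j(0)}$ to $u$.
Thus, for $W>0$,
$$
\sum_{j=1}^N\sqrt{W+2\varepsilon f_j(0)}=N\sqrt W+O(\varepsilon^3).
$$
The coefficient of $\varepsilon^2$ gives $\sum_jf_j(0)^2=0$, so all $f_j(0)$ vanish.
The same scaling can be centred at any nearby point of $\cC_+$.
Hence all $f_j$ vanish identically, which is a contradiction.
\end{proof}

\subsection{Different chains with the same ends}\label{sec:two}

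Finitely many elements of $\overline\cL$ can always be regarded as holomorphic germs at a generic point of $\cP$.
An automorphism $\sigma$ of $\overline\cL$ that fixes $\cL_I$ commutes with differentiation on the elements algebraic over $\cL_I$.
So, if $M_{j-1}$ and $M_j$ are algebraic over $\cL_I$, then $\sigma M_j$ is obtained from $\sigma M_{j-1}$ by the reflection in a complex curve traced by $\sigma n_j$.
That curve is not a line, and it is a conic only if $\cC$ is one.

\begin{lemma}\label{lem:past}
Suppose that an automorphism $\sigma$ of $\overline\cL$ fixes $\cL_{[-N,0]\cup\{N\}}$ and moves $M_1$.
Then $M_1$ is algebraic over $\cL_{[-N,0]}$.
\end{lemma}

\begin{proof}
It is enough to show that $\sigma M_1$ is algebraic over $\cL_{[-N,0]}$.
By Proposition \ref{prop:det}, it is algebraic over $\cL_{\{0,N\}}$.

Take coordinates $(u,W)$ for $M_0$ in which $\cC_+$ is given by $W=0$, and let $n(u)$ be the point $(u,0)$.
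Near the diagonal, $(u,\sqrt W)$ are coordinates on $\cP$, and the reversal changes the sign of $\sqrt W$.
Near a generic point of the diagonal, the line $\sigma\Pi_1$ is a holomorphic function of $(u,W^{1/e})$ for some $e$, and this function has rank one.
Its value $\ell(u)$ at $W=0$ passes through $n(u)$, so it is not constant.
By the rank theorem, $\sigma\Pi_1=\ell(r)$ for a function $r$ that equals $u$ at $W=0$.

If the lines $\ell(u)$ are tangent to $\cC$, then $\sigma\Pi_1$ is $\Pi_0$ or $\Pi_1$.
Since $\sigma$ moves $M_1$, it is $\Pi_0$, and $\sigma M_1=M_{-1}$.

Otherwise $\ell(u)$ is transversal to $\cC$ at a generic point.
Regard $\ell$ as a covector.
Differentiating $\ell(u)\cdot n(u)=0$, we get $\ell_u\cdot n\neq0$.
So the equation $\ell(r)\cdot M_0=0$ defines $r$ as a holomorphic function of $M_0$.
Then $\sigma M_1$ is a meromorphic function of $M_0$, and it is invariant under the reversal.
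Applying the reversal to its equations over $\cL_{\{0,N\}}$, we get equations over $\cL_{\{-N,0\}}$.
\end{proof}

Consider the Clifford algebra of the form, in which the product of two vectors is $ab=\langle a,b\rangle+a\wedge b$.
For normalized vectors we have $R_nM=nMn$.
To a chain of reflections we attach the product $g=n_N\cdots n_1$, so that $M_N=gM_0g^{-1}$.

\begin{lemma}\label{lem:frame}
For normalized vectors, $2\,dg=(dM_N\,g-g\,dM_0)M_0$.
\end{lemma}

\begin{proof}
Let $N=1$.
The vectors $n$ and $n'$ anticommute, so \eqref{eq:t} gives $dn\,M_0=-M_1\,dn$.
Differentiating $M_1n=nM_0$, we get $dM_1\,n-n\,dM_0=2\,dn\,M_0$, and $M_0^2=1$.
For general $N$, apply the Leibniz rule; the intermediate terms cancel because $M_jn_j=n_jM_{j-1}$.
\end{proof}

The next lemma is a converse of the Desargues involution theorem.
In the Euclidean case it is closely related to Glutsyuk's classification of $4$-reflective complex billiards \cite{Glu17}.

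\begin{lemma}\label{lem:four}
Let $A\ne B$ and $M\neq\tilde M$ be germs of biholomorphic maps from a surface to $\mathbf{CP}^2$.
Suppose that
$$
M=R_aA,\qquad B=R_bM,\qquad \tilde M=R_{\tilde a}A,\qquad B=R_{\tilde b}\tilde M
$$
are reflections in curves traced by $a$, $b$, $\tilde a$, $\tilde b$, none of which is a line.
If the Clifford products $ba$ and $\tilde b\tilde a$ are proportional, then $a$ traces a conic.
\end{lemma}

\begin{proof}
By the assumptions, each of $a$, $\tilde b$ differs from each of $b$, $\tilde a$.
The point $M$ is the intersection of the tangents at $a$ and $b$, so $a$ and $b$ move independently.
Hence the line $L$ through $a$ and $b$ fills an open set of lines.
Since $b\wedge a$ is proportional to $\tilde b\wedge\tilde a$, all four points belong to $L$.

Let $L$ be generic.
If the form has rank at least two, write the normalized points of $L$ as $\cos\phi\,e_1+\sin\phi\,e_2$ with orthonormal $e_1$, $e_2$ and $\phi\in\C/\pi\Z$.
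If it has rank one, write them as $e_1+\phi e_2$ with $e_2$ in the kernel and $\phi\in\C$.
The proportionality becomes
\begin{equation}\label{eq:desargues}
\phi(a)+\phi(\tilde b)=\phi(b)+\phi(\tilde a).
\end{equation}
By the Desargues theorem, the sum of the values of $\phi$ at the two points where $L$ meets a conic $Q+\mu\langle\cdot,\cdot\rangle=0$ does not depend on $\mu$.
So any two conics of such a pencil also satisfy \eqref{eq:desargues}.

We compare the two solutions.
Fix a generic line $L_0=\{u=0\}$.
Consider two systems of curves, transversal to $L_0$ at the same distinct points $(0,v_i)$, and satisfying the same relation $\sum\epsilon_i\phi_i=0$, with non-zero integers $\epsilon_i$, on all nearby lines $u=\beta v+\gamma$.
Suppose that their graphs first differ at order $k\ge1$, by $c_iu^k$.
The lowest terms in the difference of the two relations give
$$
\sum_i e_ic_i(\beta v_i+\gamma)^k\equiv0
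$$
with non-zero constants $e_i$.
Any $k+1$ of these powers are linearly independent.
Therefore \emph{at least $k+2$ of the curves differ at order $k$}.

Suppose that the four points are distinct.
Let $Q$ be a conic which has the same $2$-jet as the curve $a$ and the same $1$-jet as the curve $\tilde b$ at their points on $L_0$.
These are five linear conditions.
The conic does not contain $L_0$, since its other component would then be the tangent at $a$ and would pass through $\tilde b$.
Take the conic of the pencil $Q+\mu\langle\cdot,\cdot\rangle$ through $b$; by \eqref{eq:desargues} it passes through $\tilde a$.
At most two of our curves differ from these conics at order $1$, at most three at order $2$, and at most four at any order.
So they do not differ at all.

If $a\equiv\tilde b$ and $b\not\equiv\tilde a$, then \eqref{eq:desargues} involves three curves, with weights $2,-1,-1$.
Take for $Q$ the doubled tangent at $a$.
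The same count shows that $a$ traces a line, which is excluded.
The case $b\equiv\tilde a$, $a\not\equiv\tilde b$ is symmetric.
Finally, if both pairs coincide, then $2\phi(a)=2\phi(b)$ and $a\neq b$, so $\langle a,b\rangle\equiv0$.
This is impossible, because $a$ and $b$ move independently and each of them spans $\C^3$.
\end{proof}

\section{Integrable homoclinic trajectories}\label{sec:homoclinic}

In this section, we introduce integrability along a homoclinic trajectory and prove that it characterizes conics.
We continue the invariant curves to the complex domain in Section \ref{sec:branch} and compactify them in Section \ref{sec:tori}.
In Section \ref{sec:flat} we describe the Lazutkin parameter globally, and in Section \ref{sec:end} we show that $t^2$ is an integral of an iterate of $T$.

\subsection{Moser's coordinates}

Let $z\in\cP$ be a point of a regular hyperbolic periodic trajectory.
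Take a multiple $p$ of the period such that $F=T^p$ has positive multipliers at $z$.
By Moser's theorem \cite{Mos}, there are real-analytic coordinates $(x,y)$ centred at $z$ in which $\omega$ is a constant multiple of $dx\wedge dy$ and
$$
F(x,y)=\bigl(\Lambda x,\ \Lambda^{-1}y\bigr),\qquad \Lambda=\Lambda(E),\quad E=xy,\quad\Lambda(0)>1.
$$
Consider a regular \emph{homoclinic} trajectory, that is, a non-periodic one which tends to the periodic trajectory in both directions.
It contains points $P=(x_0,0)$ and $G(P)=(0,y_0)$ of the chart, where $G=T^N$ and $N>0$.
We may assume $x_0>0$.

\begin{definition}\label{def:integrable}
The homoclinic trajectory is \emph{integrable} if $E\circ G=E$ near $P$.
\end{definition}

Until the end of Section \ref{sec:homoclinic}, \emph{we suppose that the trajectory is integrable and that $\cC$ is not a conic}.

We use $(x,E)$ as coordinates near $P$, and write $G=(\tilde x,\tilde y)$.
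The preservation of area reads $d\log x\wedge dE=-d\log\tilde y\wedge dE$.
Hence
$$
G(x,E)=(Ex/c,\ c/x),\qquad c=c(E),\quad c(0)\neq0.
$$
Denote by $M_j(x,E)$ the germ of $M_j$ at $P$, and by $M_j^z(x,y)$ its germ at $z$.
For $0\le i<p$ and large $l$, we have
\begin{equation}\label{eq:ends}
\begin{aligned}
M_{i-lp}(x,E)&=M_i^z\bigl(\Lambda^{-l}x,\ \Lambda^lE/x\bigr),\\
M_{N+i+lp}(x,E)&=M_i^z\bigl(\Lambda^lEx/c,\ \Lambda^{-l}c/x\bigr).
\end{aligned}
\end{equation}
These formulae make sense for complex $x$ of any argument.

\subsection{Absence of branching}\label{sec:branch}

\begin{proposition}\label{prop:nobranch}
Each $M_j(x,E)$ extends to a meromorphic map on a neighbourhood of $\C^*\times\{0\}$.
It equals $M_j^z(x,E/x)$ for small $|x|$, and $M^z_{j-N}(Ex/c,c/x)$ for large $|x|$.
\end{proposition}

\begin{proof}
Fix an annulus $\cA=\{R^{-1}\le|x|\le R\}$ containing $x_0$.
Let $\cK$ be the field of germs of meromorphic functions along $\cA\times\{0\}$.
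By \eqref{eq:ends}, there is $J$ such that the normalized vectors $M_j$ with $|j|\ge J$ are holomorphic along $\cA\times\{0\}$.
So $\cL_{\{|j|\ge J\}}\subset\cK$.
By Proposition \ref{prop:det}, $\cL$ is algebraic over this subfield.
Thus all $M_j$ are algebraic over $\cK$, and we may regard $\overline\cL$ as a subfield of $\overline\cK$.

Suppose that some $M_j$ branches over a germ of a curve $\cB\neq\{E=0\}$ at a point of $\cA\times\{0\}$.
Let $\sigma\in\mathrm{Gal}(\overline\cK/\cK)$ be a local monodromy around $\cB$, that is, an element of an inertia group, which moves $M_j$.
It commutes with differentiation, preserves $\overline\cL$, and fixes every algebraic function that is unramified over $\cB$.
We derive a contradiction in three steps.

\emph{Step 1: each segment can be reached in a second way.}
In this proof, Clifford products are considered up to a factor.
By Lemma \ref{lem:frame}, the normalized product $n_J\cdots n_{-J+1}$ solves a linear system with coefficients holomorphic along $\cA\times\{0\}$.
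So it is unramified, and $\sigma$ fixes it.
Let $M_{b-1}$ be the last of the points $M_j$ moved by $\sigma$, and $r=b+J$.
Then $\sigma$ fixes $n_j$ for $j>b$, and therefore it fixes $n_b\cdots n_{b-r+1}$.
Extend the shift to $\overline\cL$ and conjugate $\sigma$ by its powers.
For every $i\in\Z$ we get an automorphism $\tau_i$ of $\overline\cL$ such that
\begin{equation}\label{eq:tau}
\tau_i\ \text{fixes}\ \cL_{(-\infty,i-r]},\ M_i\ \text{and}\ n_i\cdots n_{i-r+1},\qquad \tau_iM_{i-1}\neq M_{i-1}.
\end{equation}

\emph{Step 2: nothing branches in the distant past.}
Apply Lemma \ref{lem:past}, after a shift, to the first of the points $M_j$ moved by $\sigma$.
We find that $M_1$ is algebraic over $\cL_{[-m,0]}$ for some $m$.
By induction, so are all $M_j$ and $n_j$ with $j\ge1$.

Consider the minimal polynomials of the coordinates of $n_1,\dots,n_r$ over $\cL_{[-m,0]}$.
Their coefficients are meromorphic at $z$.
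So near $z$ all their roots are unramified outside a curve $y\,H(x,y)=0$, where $H$ is holomorphic and $H(x,0)\not\equiv0$.
The shift by $-k=-lp$ replaces $(x,y)$ by $(\Lambda^{-l}x,\Lambda^lE/x)$.
Choose $l$ so large that $k\ge J$ and that $H(\Lambda(0)^{-l}x,0)$ has no zeros on $\cA$.
The roots of the shifted polynomials are then unramified over $\cB$.

Let $\mathcal G=\mathrm{Gal}(\overline\cL/\cL_{(-\infty,-k]})$.
We have shown that $\sigma\in\mathcal G$ fixes all $\mathcal G$-conjugates of $n_{-k+1},\dots,n_{-k+r}$.

\emph{Step 3: a quadrilateral.}
For $j>-k$, set $g_j=n_j\cdots n_{-k+1}$, so that $M_j=g_jM_{-k}g_j^{-1}$.
Let $i$ be the smallest index such that $\sigma$ moves some $\mathcal G$-conjugate of $g_i$.
It exists because $\sigma$ moves some $M_j$, and $i>-k+r$ by Step 2.
Replacing $\sigma$ by a conjugate in $\mathcal G$, we may assume that $\sigma$ moves $g_i$ and fixes all $\mathcal G$-conjugates of $g_{i-1}$.
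Then it fixes $M_{i-1}$ and moves $n_i$, so it moves $M_i$.

By \eqref{eq:tau}, $\tau=\tau_i$ belongs to $\mathcal G$ and fixes $g_i$.
Thus $n_ig_{i-1}=(\tau n_i)(\tau g_{i-1})$, and the product
$$
(\tau n_i)\,n_i=(\tau g_{i-1})\,g_{i-1}^{-1}
$$
is fixed by $\sigma$.
So is the point $\tau M_{i-1}$.
Hence Lemma \ref{lem:four} applies to
\begin{gather*}
A=M_{i-1},\qquad B=\tau M_{i-1},\qquad M=M_i,\qquad \tilde M=\sigma M_i,\\
a=n_i,\qquad b=\tau n_i,\qquad\tilde a=\sigma n_i,\qquad\tilde b=\sigma\tau n_i.
\end{gather*}
It shows that $\cC$ is a conic, contrary to our assumption.

So $M_j$ can branch only over $E=0$.
The fundamental group of the product of an annulus and a punctured disc is abelian, and the germ of $M_j$ at $P$ is holomorphic.
Hence there is no branching over $E=0$ either.

Finally, continue $M_j$ through real points near the segment from $P$ to $z$.
By Lemma \ref{lem:analytic}, we arrive at $M_j^z(x,E/x)$.
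This germ is single-valued around a small circle $|x|=\mathrm{const}$, so $M_j$ is single-valued.
The formula for large $|x|$ follows in the same way from $M_j=M_{j-N}\circ G$, using the segment from $G(P)$ to $z$.
\end{proof}

\subsection{Elliptic curves}\label{sec:tori}

Set $\mu=E/c$ and $q=\mu^p\Lambda^{-N}$, and consider the elliptic curves
$$
\mathbf T_E=\C^*/q^{\Z},\qquad 0<|E|<\varepsilon.
$$

\begin{proposition}\label{prop:tori}
For small $\varepsilon$, all $M_j$ and $n_j$ are meromorphic on the total space of this family, and $M_{j+p}(x,E)=M_j(\Lambda x,E)$.
The normalized vectors $M_j$ are locally meromorphic there, and the form $\omega$ is holomorphic and nowhere zero.
The oval $\cC$ lies on an irreducible algebraic curve.
\end{proposition}

\begin{proof}
Consider any finite range of indices.
For small $\rho$ and then small $E\neq0$, the two formulae of Proposition \ref{prop:nobranch} extend $M_j$ to the annulus $|E|/\rho<|x|<\rho/|E|$.
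They also give
$$
M_{j+p}(x,E)=M_j(\Lambda x,E),\qquad M_{j+N}(x,E)=M_j(\mu x,E)
$$
wherever both sides are defined.
The images of this annulus under $1,\mu,\dots,\mu^p$ overlap consecutively, and $M_j(\mu^ix,E)=M_{j+iN}(x,E)$ extends $M_j$ to their union.
Moreover,
$$
M_j(\mu^px,E)=M_{j+pN}(x,E)=M_j(\Lambda^Nx,E).
$$
So $M_0,\dots,M_{p-1}$ descend to $\mathbf T_E$, and the other $M_j$ are their translates.
The $n_j$ are rational in the $M_j$ and their derivatives.

Each point of $\mathbf T_E$ is moved into the annulus $|E|/\rho<|x|<\rho$ by some power $\Lambda^l$.
Near that point, the normalized vector $M_{lp}$ is holomorphic, and $\omega$ is a constant multiple of $d\log x\wedge dE$.
The other normalized vectors are obtained from $M_{lp}$ by \eqref{eq:R}.

For generic $E$, the map $n_0$ is not constant on $\mathbf T_E$.
Otherwise $n_p\equiv n_0$, which is false near the diagonal.
Its image is an irreducible algebraic curve that contains an arc of $\cC$, hence all of $\cC$.
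\end{proof}

\subsection{The Lazutkin parameter on the complex curve}\label{sec:flat}

Let $X$ be the normalization of the algebraic curve from Proposition \ref{prop:tori}.
The normalized vector $n$ is defined up to the sign, so $ds^6$ is a meromorphic differential on $X$.

\begin{lemma}\label{lem:uniform}
The parametrization of $\cC_+$ by $s$ extends to a holomorphic map $\pi:\C\to X$.
\end{lemma}

\begin{proof}
Let $f$ be an affine coordinate in a chart containing $\cC$.
We need to show that $\psi(s)=f(n(s))$ extends meromorphically to $\C$.

By Proposition \ref{prop:tori}, there are a number $d$ and an open subset of $\cP$ at whose points
\begin{equation}\label{eq:progression}
f(n_{lp})=\Phi(\zeta_0+l\eta),\qquad 0\le l\le m,
\end{equation}
for every $m$.
Here $\Phi$ is an elliptic function of order at most $d$, and $\Phi$, $\zeta_0$, $\eta$ depend on the point.
For fixed $m$, the sequences of this form make a constructible subset of $\C^{m+1}$, by Chevalley's theorem.
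The Zariski closure of the image of $\cP$ under $(f(n_{lp}))_{0\le l\le m}$ is irreducible, and the image of any open set is Zariski dense in it.
So, for each $m$, \eqref{eq:progression} holds on a dense subset of $\cP$.

Apply this near the diagonal.
By Lemma \ref{lem:conic}, we get a sequence of trajectories which cross a fixed interval of $\cC_+$, satisfy \eqref{eq:progression} on it, and have $s_{(l+1)p}-s_{lp}=h(1+o(1))$ uniformly, with $h\to0$.
We pass to subsequences freely.
Each $\Phi$ has at most $2d$ critical values.
So we may choose $s_*$ in the interval, with $\psi'(s_*)\neq0$, and a disc $V$ centred at $\psi(s_*)$ which is free of them.

On the torus of $\Phi$, the preimage of $V$ has at most $d$ sheets.
Among $d+1$ consecutive points $\zeta_0+l\eta$ with $s_{lp}\to s_*$, two lie on the same sheet; let their indices be $l_0$ and $l_0+e$.
Let $\chi:V\to\C$ be a corresponding branch of $\Phi^{-1}$, and $w_k=f(n_{(l_0+ke)p})$.
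Then $\chi(w_1)-\chi(w_0)$ equals $e\eta$ modulo periods.
So the elliptic function
$$
\Psi(\zeta)=\Phi\Bigl(\chi(w_0)+\frac{\chi(w_1)-\chi(w_0)}{eh}\,\zeta\Bigr)
$$
satisfies $\Psi(keh)=w_k$.
It has a univalent inverse on $V$ which sends $w_0$ to $0$ and $w_1$ to $eh$, and $(w_1-w_0)/(eh)\to\psi'(s_*)$.
By the Koebe theorems, the functions $\Psi$ are injective and bounded on a fixed disc around $0$.
Since $\Psi(keh)=w_k$, they converge there to $\psi(s_*+\zeta)$.

The injectivity keeps the non-zero periods of $\Psi$ away from zero.
So on each compact set, the functions $\Psi$ take every value a bounded number of times.
By Montel's theorem, they converge outside the discrete set where the preimages of $0$, $1$, $\infty$ accumulate.
The limit again has locally bounded valence, so it has no essential singularities.
\end{proof}

\begin{proposition}\label{prop:flat}
The differential $ds^2$ extends from $\cC_+$ to a meromorphic differential on $X$ with poles of order at most two.
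The vector $n'=dn/ds$ is single-valued and meromorphic on $X$.
\end{proposition}

\begin{proof}
Let $\Theta$ be the discrete group of the maps $s\mapsto\theta s+\mathrm{const}$, $\theta^6=1$, that preserve $\pi$.
The pull-back of $ds^6$ by $\pi$ is $ds^6$.
Hence two points with the same generic image differ by an element of $\Theta$.
So $\pi$ identifies $\C/\Theta$ with $X$ minus a set which, by Picard's theorem, is finite.
We claim that $\Theta$ contains a translation and that always $\theta=\pm1$.

Suppose that $\cC$ does not meet the absolute.
Then $\pi$ restricted to $\R$ is a periodic regular parametrization of $\cC$.
An element of $\Theta$ with non-real $\theta$ would take $\R$ to a transversal line that is also mapped onto $\cC$.
This is impossible, because $\cC$ has no self-intersections.

In the Minkowski case, let $u$ be a local coordinate at one of the four points of $\cC$ on the absolute.
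The normalizing factor of $n$ has the order of $u^{-1/2}$, so $ds$ has the order of $u^{-1/2}du$.
These points are at finite distance in the metric $|ds|$, which is complete on $\C/\Theta$.
So they are four cone points of $\C/\Theta$.
The only discrete groups of proper motions with four cone points are generated by a lattice and a central symmetry.
The claim is proved.

Thus $ds^2$ is single-valued.
The quotient $\C/\Theta$ is compact or has cylindrical ends, and $ds^2$ has simple poles at the cone points and double poles at the ends.
Finally, by $\det(n,n',n'')=1$, the signs of $n$ and $ds$ change together.
So the algebraic function $dn/ds$ is single-valued.
\end{proof}

\subsection{Rigidity}\label{sec:end}

We can now prove the main result.

\begin{theorem}\label{th:main}
Consider the billiard within an oval in the Euclidean, Minkowski, spherical or hyperbolic plane, or the outer billiard about an oval.
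If a regular hyperbolic periodic trajectory has a regular integrable homoclinic trajectory, then the oval is a conic.
\end{theorem}

\begin{proof}
Suppose it is not.
By \eqref{eq:t}, $M_j-M_{j-1}=2t_jn_j'$.
By Propositions \ref{prop:tori} and \ref{prop:flat}, $t=t_0$ is locally meromorphic on the total space of the family $\mathbf T_E$, and $t^2$ is single-valued there.
We show that $t$ has no zeros.

Let $(\zeta,\eta)$ be coordinates at a generic point of a curve $\zeta=0$ on which $t$ vanishes.
We measure differential forms in the frame $d\zeta/\zeta$, $d\eta$.
Then $t$ and $dt$ are $O(\zeta)$, the form $ds$ is bounded by Proposition \ref{prop:flat}, and $\omega$ has exactly the order of $\zeta$ by Proposition \ref{prop:tori}.
The second formula in \eqref{eq:omega} gives $\alpha=O(\zeta)$.
Since $\alpha=\langle M_0,n_0\rangle$ is meromorphic in $(\zeta^{1/2},\eta)$, also $d\alpha=O(\zeta)$.
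Now the first formula in \eqref{eq:omega} gives $\omega=O(\zeta^3)$, a contradiction.

So $t^{-2}$ is holomorphic, and it is constant on each compact curve $\mathbf T_E$.
Hence
$$
t_p^2(x,E)=t_0^2(\Lambda x,E)=t_0^2(x,E).
$$
By Lemma \ref{lem:analytic}, the identity $t_p^2=t_0^2$ holds near the diagonal of $\cP$ as well.
By Lemma \ref{lem:conic}, $\cC$ is a conic, and so is its dual.
\end{proof}

\section{First integrals and periodic trajectories}\label{sec:poncelet}

In this section, we deduce the condition of Definition \ref{def:integrable} from more familiar ones.
Section \ref{sec:local} applies to all five billiards.
In Section \ref{sec:converse} we prove the converse of the Poncelet theorem.

\subsection{A neighbourhood of one homoclinic trajectory}\label{sec:local}

We keep the notation $z$, $F$, $P$, $G$.
A \emph{single-round} periodic point is a fixed point $Z$ of some $F^l\circ G$, close to $P$, such that $G(Z),F(G(Z)),\dots,F^l(G(Z))$ stay in Moser's chart.
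We call it \emph{isolated} if it is isolated among the fixed points of $F^l\circ G$.

\begin{theorem}\label{th:local}
For any of the five billiards, consider a regular homoclinic trajectory of a regular hyperbolic periodic trajectory.
If the oval is not a conic, then:
\begin{itemize}
\item[(a)] all single-round periodic points in some neighbourhood of $P$ are isolated;
\item[(b)] every $C^\infty$ first integral defined near the closure of the homoclinic trajectory has a constant Taylor series at $z$.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem \ref{th:main}, $E\circ G\not\equiv E$.

(a) In a small complex neighbourhood of $P$, the set $E\circ G=E$ is a finite union of irreducible curves through $P$.
It contains all single-round points of that neighbourhood, since $F$ preserves $E$.
If one of them is not isolated, then the equation $\Lambda(E)^l\tilde x=x$ holds on a whole irreducible curve.
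At $P$ it reads $0=x_0$, which is false.

(b) The Taylor series of an integral $I$ at $z$ is invariant under $F$, so it is a series $\hat I(E)$.
A point near $P$ or $G(P)$ with $E\neq0$ has an iterate in the chart with $x,y=O(|E|^{1/2})$.
Therefore $\hat I(E)$ is also the Taylor series of $I$ at $P$ and at $G(P)$, and $\hat I(E\circ G)=\hat I(E)$.

If $\hat I$ is not constant, write $\hat I-\hat I(0)=aS(E)^\nu$ with $S(E)=E+O(E^2)$.
Then $S(E\circ G)=\pm S(E)$.
The plus sign gives $E\circ G=E$.
The minus sign gives $E\circ G=-E+O(E^2)$, and the preservation of area yields $G(x,0)=(0,xy_0/x_0)$.
By Lemma \ref{lem:analytic}, this holds for $0\le x\le x_0$.
So $G$ fixes $z$ and sends the unstable direction to the stable one.
This is impossible, since $G$ commutes with $F$.
\end{proof}

\subsection{Poncelet families}\label{sec:converse}

Consider now an oval in the Euclidean, spherical or hyperbolic plane.
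The billiard map is an area-preserving twist map of the annulus $\cP\setminus\mathrm{diagonal}$.
A \emph{Poncelet family} is an invariant non-contractible simple closed curve in this annulus, all of whose points are periodic.
The polygons inscribed in the oval and circumscribed about a convex caustic give such a family if they all close, but we do not require the caustic to be convex.

We will use the following standard facts, see \cite{MF}.
Invariant non-contractible curves are Lipschitz graphs, and those with rotation numbers in a compact subinterval of $(0,1)$ form a compact set.
Disjoint ones have different rotation numbers.
A periodic trajectory on such a curve is the longest among the inscribed polygons with the same number of vertices and the same rotation number.

\begin{proposition}\label{prop:farey}
Let $m/p\in(0,1)$ be in lowest terms.
Suppose that the longest trajectory of period $p$ and rotation number $m/p$ is unique and hyperbolic.
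If there are Poncelet families for infinitely many rotation numbers $m_k/p_k$ with $|m_kp-mp_k|=1$, then the oval is a conic.
\end{proposition}

\begin{proof}
Denote the families by $\Gamma_k$.
We may assume that they converge to an invariant graph $\Gamma$, and that $m_kp-mp_k=1$, the other sign being symmetric.
The rotation number of $\Gamma$ is $m/p$.
Its only periodic points are the $p$ points of the longest trajectory; let $z$ be one of them.

Lift the maps to the universal cover, with the deck translation equal to $1$.
The lift $\tilde F=\tilde T^p-m$ has translation number $1/p_k$ on $\Gamma_k$, so it moves all points of $\Gamma_k$ forward.
Hence it moves all non-periodic points of $\Gamma$ forward.
Thus the arc of $\Gamma$ just after $z$ is unstable, the arc just before $z$ is stable, and the multipliers of $F$ are positive.

Take a point $P$ of $\Gamma$ just after $z$, and $N>0$ with $Nm\equiv-1\pmod p$.
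The lift $\tilde G=\tilde T^N-(Nm+1)/p$ sends $z$ to the preceding periodic point.
So it sends $P$ to the stable arc of $z$.
Increasing $N$ by a multiple of $p$, we make the arc of $\Gamma$ from $\tilde G(P)$ to $P$ lie in Moser's chart.

Since $mp_k\equiv-1\pmod p$, the number $l=(p_k-N)/p$ is an integer, and it is positive for large $k$.
On $\Gamma_k$, the translation number of $\tilde F^l\tilde G$ is
$$
\frac l{p_k}+\frac{Nm_k}{p_k}-\frac{Nm+1}p=0 .
$$
All points of $\Gamma_k$ are periodic, so $\tilde F^l\tilde G$ is the identity there.
For $Z\in\Gamma_k$ near $P$, the points $\tilde F^i\tilde G(Z)$, $0\le i\le l$, move monotonically along $\Gamma_k$ from $\tilde G(Z)$ to $Z$.
So they stay in the chart.
Thus $P$ is a limit of non-isolated single-round periodic points, and Theorem \ref{th:local}(a) applies.
\end{proof}

A \emph{diameter} of an oval is a chord of maximal length.
It is \emph{non-degenerate} if the Hessian of the length is non-degenerate at its pair of ends, and then it is a hyperbolic trajectory of period two \cite{MM}.
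A unique non-degenerate diameter exists for an open dense set of ovals, which includes all ellipses other than circles.

\begin{theorem}[Converse of the Poncelet theorem]\label{th:poncelet}
Consider an oval with a unique non-degenerate diameter in the Euclidean, spherical or hyperbolic plane.
If it has a Poncelet family with rotation number $n/(2n+1)$ for infinitely many $n$, then it is an ellipse.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:farey} with $m/p=1/2$.
\end{proof}

\begin{corollary}[The Birkhoff conjecture near the diameter]\label{cor:birkhoff}
Consider an oval with a unique non-degenerate diameter in one of these three planes.
Suppose that an open annulus in the phase space is continuously foliated by invariant non-contractible curves, whose rotation numbers fill an interval $(1/2-\varepsilon,1/2)$.
Then the oval is an ellipse.
\end{corollary}

\begin{proof}
The rotation number is strictly monotone across the leaves.
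So the displacement of $\tilde T^{2n+1}-n$ is positive on one side of the leaf with rotation number $n/(2n+1)$, and negative on the other.
It therefore vanishes on that leaf, which is a Poncelet family.
\end{proof}

\begin{remark}
Analyticity of the oval and hyperbolicity of the periodic trajectory are used throughout the proof.
We do not treat ovals with degenerate or several diameters in Theorem \ref{th:poncelet}, nor integrability near the boundary, where there is no separatrix.
\end{remark}

\begin{example}
Let us exhibit the trajectories of Theorem \ref{th:main} for the ellipse $u^2/a+v^2/b=1$ in the Minkowski plane.
Its foci $(\pm\sqrt{a+b},0)$ lie outside the table, and a trajectory directed to one of them is directed to the two foci alternately \cite{DR}.
Two reflections act on the vertices of such trajectories by a projective transformation of the ellipse, which fixes $(\pm\sqrt a,0)$ with the multipliers
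$$
\left(\frac{\sqrt{a+b}-\sqrt a}{\sqrt{a+b}+\sqrt a}\right)^{\pm2}.
$$
So the horizontal axis is a hyperbolic trajectory, and the other regular trajectories through these foci are homoclinic to it.
The parameter of the caustic is a non-constant analytic integral near each of them.
By Theorem \ref{th:local}, no other oval in the Minkowski plane has even one homoclinic trajectory with this property.
\end{example}

\end{document}
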